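\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Prediction of a Binary Sequence with Advice from Arbitrarily Many History-Dependent Experts, and Blanket Times of Nonreversible Markov Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An investor bets on a stock that an adversarial market moves up or down, and she tries to keep pace with the best of a family of experts. We allow an \emph{arbitrary} family, finite or infinite, whose bids are functions of the state of a strongly connected finite automaton driven by the stock. We show that the optimal regret after $N$ steps is $\sqrt N$ times the Gaussian width of the family, with a relative error bound that does not depend on the family. We also determine, up to constant factors, when this continuum description becomes valid. For experts who remember $d$ days, and whose bids stay a fixed distance below the investor's limit, the threshold is $N\asymp d^2 2^d$. For an investor with no limit on her bids we find the threshold for every such automaton: it is the squared expected maximum of a Gaussian process built from commute times. The same ideas show that the blanket time of every finite irreducible continuous-time Markov chain is comparable to this quantity. For reversible chains that is a theorem of Ding, Lee, and Peres.
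\end{abstract}

\section{Introduction}\label{sec:intro}

In prediction with expert advice \cite{CBL}, a forecaster is judged by her regret, the amount by which she trails the expert who turns out best. One of the oldest examples is the prediction of a binary sequence \cite{Cover}. Following Drenska and Kohn \cite{DK}, we think of the sequence as the moves of a stock, the forecaster as an investor, and her opponent as the market.

Drenska and Kohn asked for the exact prefactor of $\sqrt N$ in the regret when the experts look at the last $d$ moves. They observed that the problem has two timescales: the history changes quickly and the regret slowly. For two experts and $d\le4$ they averaged out the fast scale, obtaining a PDE that reduces to a heat equation. Drenska and Calder \cite{DC,CD} extended this to any fixed $d$ and any fixed number of experts. For the classic notion of regret, the additive error in \cite{CD} is of order $d\log N$, with a constant that depends on the number of experts and on an ellipticity hypothesis.

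These results fix finitely many experts and then let $N\to\infty$. The families of greatest interest, such as Markov predictors and linear autoregressive rules \cite{FMG,CBL99}, are huge or infinite, and one wants their memory to grow with $N$. Does the heat equation still give the right answer? How long must the game last before the two timescales separate? This paper answers both questions:
\begin{enumerate}
\item[(a)] we find the optimal prefactor for \emph{every} family of experts, with an error estimate whose constants are absolute;
\item[(b)] we show that the resulting condition on $N$ has the optimal order, both for the game of \cite{DK} and for an investor with unrestricted bids on any state graph; and
\item[(c)] we identify the latter threshold as a blanket time, by extending the blanket time theorem of Ding, Lee, and Peres \cite{DLP} to nonreversible Markov chains.
\end{enumerate}

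Here is the result for the game of \cite{DK}. Let $F$ be any family of at least two functions $q:\{\pm1\}^d\to[-\mu,\mu]$, where $\mu<1$, and let the investor bid in $[-1,1]$. The \emph{Gaussian width} of $F$ is $w(F)=2^{-d/2}\,\EE\sup_{q\in F}\sum_m q(m)g_m$, where the $g_m$ are independent standard normals. For $N\ge d2^d$, the optimal worst-case regret $U_N$ satisfies
\begin{equation}\label{eq:intro}
\left|\frac{U_N}{\sqrt N\,w(F)}-1\right|\le
C\sqrt{\frac{d2^d}{N}\log\frac{eN}{d2^d}}+\frac{d^22^d}{(1-\mu)^2N},
\end{equation}
where $C$ is an absolute constant. Thus the ratio tends to $1$, uniformly over all families, when $N\gg d^22^d$. When $2^d\le N\ll d^22^d$, there are families for which it tends to infinity.

Why are there two error terms? The first is statistical. Even if the market tosses coins, the states need time to be visited with their proper frequencies. The second is strategic. By giving the investor an occasional sure gain, the market can steer the history toward states where the experts disagree. This remains profitable well after the frequencies have settled. Steering is useless against an investor whose bids are unrestricted, and then only the first term is present.

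How can the estimate be independent of the family? We do not Taylor expand the solution of the limiting PDE, as is done in \cite{DK,CD}. We give each state its own clock, and use a heat equation with one time variable per state. By convexity, its solution is increasing in each of these variables. The regret is therefore trapped between two values of the heat equation's solution, at slightly different times, once the clocks are under control. The fluctuations of the clocks are themselves essentially the gains of a special family of experts, so the same comparison controls them too.

That special family also shows that the threshold is sharp. Its members bet that a given edge of the state graph will be underused. They cannot win much, since no edge is used a negative number of times. The heat equation does not see this restriction, so it overestimates their gains when $N$ is small. A version of this argument gives the result on blanket times. The proof in \cite{DLP} relies on an isomorphism theorem between local times and the Gaussian free field, which requires reversibility.

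We briefly discuss other related work. The representation of a game's value as an expectation over coin tosses goes back to Cover \cite{Cover}; see also \cite{CFH}. Cesa-Bianchi and Lugosi \cite{CBL99} studied how regret depends on the geometry of the family. For static experts the regret is a Rademacher average. For history-dependent ones they obtained general bounds, and the order of magnitude in particular examples. The corresponding martingale quantity is the sequential Rademacher complexity \cite{RST}. Block, Dagan, and Rakhlin \cite{BDR} bounded it above using majorizing measures. They asked about matching lower bounds, and about a contraction principle on a fixed tree. Corollary \ref{cor:geometry} supplies both for sufficiently deep trees generated by a strongly connected finite automaton. A different line of work lets the market choose the experts' outcomes directly. The PDE is then fully nonlinear; see \cite{DK2,BEK,CD5,CD6}.

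Section \ref{sec:start} sets up the problem and ends with a summary of our results. Section \ref{sec:bounds} proves the upper and lower bounds, and Section \ref{sec:sharp} shows that the thresholds are sharp. The theorem on blanket times does not involve the game, so we prove it in an Appendix.

\section{Getting started}\label{sec:start}

This section describes the game, the graph, and the heat equation. Throughout the paper, $c$ and $C$ denote positive absolute constants, whose values may change from line to line.

\subsection{The game}

The experts' memory is a finite set $M$ of at least two states. If the state is $m$ and the stock moves by $b=\pm1$, the next state is $m_b$; we also write $m_\pm$. We assume that the resulting directed graph is strongly connected. The main example is the \emph{de Bruijn graph}, in which $M=\{\pm1\}^d$ records the last $d$ moves.

Fix $0<\mu<1$. The experts form a nonempty set $F$ of functions $q:M\to[-\mu,\mu]$. At step $k=0,\dots,N-1$ the state is $m_k$. The investor bids $f_k$, the market then chooses $b_k$, and her regret with respect to expert $q$ changes by $b_k(q(m_k)-f_k)$. She starts with a bounded vector of regrets $x=(x_q)_{q\in F}$, and she wants to minimize the supremum of her final regrets.

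We write $U_N(m_0,x)$ for the value of this game when her bids must satisfy $|f_k|\le1$, as in \cite{DK,CD}. We write $V_N(m_0,x)$ for the value when they are unrestricted. Clearly $V_N\le U_N$.

The experts' gains depend on the moves only through the vector $S\in\RR^M$ with entries $S_m=\sum_{k<N}b_k\one\{m_k=m\}$. So we define, for $y\in\RR^M$,
\[
\Phi(y)=\sup_{q\in F}\,\bigl(x_q+\langle q,y\rangle\bigr),\qquad
\Psi(y)=\sup_{q\in F}\,\langle q,y\rangle .
\]
These functions are convex and $\mu$-Lipschitz in each coordinate, and
\begin{equation}\label{eq:subadd}
\Phi(y+y')\le\Phi(y)+\Psi(y').
\end{equation}

\subsection{The underlying graph and its timescales}\label{sec:graph}

The \emph{coin walk} is the walk on $M$ driven by independent fair moves. Let $p$ be its stationary distribution, and let $h_m(z)$ be its expected time to reach $m$ from $z$, with $h_m(m)=0$. We set
\[
\kappa(m,m')=h_m(m')+h_{m'}(m),\qquad H=\max_{m,z}h_m(z),\qquad
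\beta_m(z)=\tfrac12\bigl(h_m(z_+)-h_m(z_-)\bigr).
\]
Thus $\kappa$ is the commute time. The mean return time to $m$ is $1/p_m$. It follows that $1/p_m\le\kappa(m,m')\le2H$ for $m'\ne m$, and that
\begin{equation}\label{eq:poisson}
h_m(z_b)-h_m(z)=-1+\frac{\one\{z=m\}}{p_m}+b\,\beta_m(z).
\end{equation}
This is an instance of the graph Poisson equation used in \cite{CD}. Let $n_m$ be the number of steps taken from $m$. Summing \eqref{eq:poisson} gives, for \emph{any} sequence of $N$ moves,
\begin{equation}\label{eq:counts}
\frac{n_m}{p_m}-N=h_m(m_N)-h_m(m_0)-\langle\beta_m,S\rangle .
\end{equation}

Let $g$ and $g'$ be independent standard Gaussian vectors in $\RR^M$, and define
\[
Z_m=\sqrt{p_m}\,g_m,\qquad \zeta_m=\langle\beta_m,Z\rangle,\qquad
\eta_m=\frac1{\sqrt2}\Bigl(\zeta_m+\frac{g_m'}{\sqrt{p_m}}\Bigr).
\]
The Gaussian width of $F$ and the \emph{statistical timescale} of the graph are
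\[
w=w(F)=\EE\Psi(Z),\qquad T=\bigl(\EE\max_m\eta_m\bigr)^2 .
\]
The next lemma shows that $T$ is determined by the commute times. (That $\sqrt\kappa$ is a Euclidean metric is known \cite{DS}.)

\begin{lemma}\label{lem:T}
We have $\EE(\eta_m-\eta_{m'})^2=\kappa(m,m')$ and $H\le2\pi T$. Moreover the norm
\[
\|y\|=\max_m\Bigl(|\langle\beta_m,y\rangle|+2|y_m|/p_m\Bigr)
\]
satisfies $\EE\|Z\|\le C\sqrt T$.
\end{lemma}

\begin{proof}
Fix $m\ne m'$, and let $h=h_m-h_{m'}$ and $a=\one_m/p_m-\one_{m'}/p_{m'}$. By \eqref{eq:poisson}, the average of $h(z_+)$ and $h(z_-)$ is $h(z)+a(z)$. Stationarity therefore gives
\[
\EE(\zeta_m-\zeta_{m'})^2=\sum_zp_z\bigl[h(z)^2-(h(z)+a(z))^2\bigr]
=2\kappa(m,m')-\frac1{p_m}-\frac1{p_{m'}} .
\]
This proves the first assertion. The second follows, since $\sqrt T\ge\EE\max\{\eta_m,\eta_{m'}\}=\sqrt{\kappa(m,m')/2\pi}$.

By Jensen's inequality, $\EE\max\zeta_m$ and $\EE\max g_m/\sqrt{p_m}$ are both at most $\sqrt{2T}$. The function $\sum_mp_mh_m$ is harmonic by \eqref{eq:poisson}, hence constant. So $\sum_mp_m\zeta_m=0$, and $\EE\max|\zeta_m|\le\EE(\max\zeta_m-\min\zeta_m)\le2\sqrt{2T}$. Similarly, $\max|g_m|/\sqrt{p_m}$ is bounded by the size of any one term plus the range of the terms, so its mean is at most $\sqrt{2H}+2\sqrt{2T}$.
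\end{proof}

Our second timescale measures how long a single move is remembered. Start two walks at $z_+$ and $z_-$ and drive them with the same coins. Let $\Lambda\in[0,\infty]$ be the maximum over $z$ of the expected number of times at which they are in different states. The \emph{strategic timescale} is
\[
T'=\frac{\Lambda^2}{(1-\mu)^2\min_mp_m}.
\]

For the de Bruijn graph, $p_m=2^{-d}$ and $\Lambda=d$. The mean waiting time for a given word of length $d$ is less than $2^{d+1}$, so $2^d\le\kappa(m,m')\le2^{d+2}$ for $m\ne m'$. The Sudakov--Fernique inequality \cite{LT} then compares $\eta$ with $2^d$ independent normals, and we obtain
\begin{equation}\label{eq:debruijn}
c\,d2^d\le T\le C\,d2^d,\qquad T'=\frac{d^22^d}{(1-\mu)^2}.
\end{equation}

\subsection{The dynamic programming principle}

A \emph{policy} for the market decides at each step, on the basis of the earlier moves, either to toss a fair coin or to \emph{force} a particular move. We write $J$ for the number of forced moves.

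\begin{lemma}\label{lem:dpp}
We have $V_N=\EE\Phi(S)$ for the coin walk, and $U_N=\max\EE[\Phi(S)-J]$, where the maximum is over all policies.
\end{lemma}

\begin{proof}
Adding a constant to every $x_q$ adds that constant to the value. Let $A_b$ be the value with $N-1$ steps left, in state $m_b$, with regrets $x_q+bq(m)$. Then the value with $N$ steps left, in state $m$, is $\min_f\max\{A_+-f,\,A_-+f\}$. If $f$ is unrestricted, the best bid is $\frac12(A_+-A_-)$ and the value is $\frac12(A_++A_-)$. If $|f|\le1$, the best bid is the same number truncated to $[-1,1]$, and the value is
\[
\max\bigl\{\tfrac12(A_++A_-),\ A_+-1,\ A_--1\bigr\}.
\]
The three terms correspond to the three options of a policy, and the lemma follows by induction.
\end{proof}

The proof describes exactly optimal strategies. Our task is to determine what they achieve.

\subsection{A heat equation with one clock per state}

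The continuum approximation to the value, when time $t$ remains, is
\[
u(t)=u(t,x)=\EE\Phi(\sqrt t\,Z).
\]
In particular $u(t,0)=w\sqrt t$. For finite $F$, this function solves the heat equation
\[
u_t=\frac12\sum_{q,r\in F}\Bigl(\sum_mp_m\,q(m)r(m)\Bigr)u_{x_qx_r},\qquad u(0,x)=\max_qx_q,
\]
which may be degenerate. For two experts on the de Bruijn graph, this is the heat equation of \cite{DK} with time reversed. By \eqref{eq:subadd},
\begin{equation}\label{eq:time}
u(t')-u(t)\le(\sqrt{t'}-\sqrt t)\,w\qquad\text{for }t'\ge t\ge0 .
\end{equation}

Our proofs use a function with a separate time variable $\tau_m\ge0$ for each state:
\[
P(y,\tau)=\EE\Phi\bigl(y+(\sqrt{\tau_m}\,g_m)_{m\in M}\bigr).
\]
Evidently $P(0,tp)=u(t)$ and $P(y,\tau)\ge\Phi(y)$. Where all the $\tau_m$ are positive, $P$ is smooth, $|P_{y_m}|\le\mu$, and
\begin{equation}\label{eq:heat}
P_{\tau_m}=\tfrac12P_{y_my_m},\qquad 0\le P_{y_my_m}\le\tau_m^{-1/2}.
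\end{equation}
The last inequality comes from one Gaussian integration by parts.

We shall also use the standard fact \cite{LT} that every seminorm $|\cdot|$ satisfies
\begin{equation}\label{eq:fernique}
\EE\exp\bigl(c|Z|^2/K^2\bigr)\le2\qquad\text{whenever }K>0\text{ and }\EE|Z|\le K .
\end{equation}

\subsection{Summary of our main results}

\begin{itemize}
\item Theorems \ref{thm:upper} and \ref{thm:lower} compare the game with the heat equation for every family $F$. For $N\ge T$, the error in $V_N$ is at most $Cw\sqrt{T\log(eN/T)}$. For $U_N$ there is an additional term $wT'/\sqrt N$. No nondegeneracy of the family is assumed.
\item Theorem \ref{thm:statistical} shows, on every graph, that the approximation of $V_N$ fails by an unbounded factor when $N/T\to0$. Theorem \ref{thm:strategic} shows, on the de Bruijn graph, that the approximation of $U_N$ fails by an unbounded factor when $N\ge 2^d$ and $N/T'\to0$. We do not claim that $T'$ is sharp on other graphs.
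\item Theorem \ref{thm:blanket} determines the blanket time of every finite irreducible continuous-time Markov chain up to constant factors. For the coin walk run in continuous time, it is comparable to $T$.
\end{itemize}

\section{Upper and lower bounds for an arbitrary family}\label{sec:bounds}

We first embed the coin walk in a Brownian motion and prove two comparison lemmas. We then estimate the time spent in each state. The bounds on the regret follow by combining these ingredients.

\subsection{Two comparison lemmas}

Let $W$ be a standard Brownian motion. Set $\theta_0=0$, and let $\theta_{k+1}$ be the first time after $\theta_k$ at which $|W-W_{\theta_k}|=1$. The increments $W_{\theta_{k+1}}-W_{\theta_k}$ are fair coins. Each duration $\theta_{k+1}-\theta_k$ has mean $1$, given the past.

In both lemmas, $z(s)$ is a predictable $M$-valued process, $a(s)$ is a predictable process with $|a|\le1$, and
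\[
Y_m=\int_0^{\theta_N}\one\{z(s)=m\}\,a(s)\,dW_s,\qquad
[Y_m]=\int_0^{\theta_N}\one\{z(s)=m\}\,a(s)^2\,ds .
\]
The essential feature is that only one coordinate moves at a time.

\begin{lemma}\label{lem:domination}
Suppose $[Y_m]\le vp_m$ almost surely for every $m$, where $v$ is a constant. Then $\EE\varphi(Y)\le\EE\varphi(\sqrt v\,Z)$ for every convex $\varphi\ge0$.
\end{lemma}

\begin{proof}
Take $g$ independent of $W$, and put $G_m=Y_m+(vp_m-[Y_m])^{1/2}g_m$. For $\lambda\in\RR^M$, the quadratic variation of $\langle\lambda,Y\rangle$ is $\sum\lambda_m^2[Y_m]$, which is bounded. Hence
\[
\EE e^{\langle\lambda,G\rangle}
=e^{\frac v2\sum p_m\lambda_m^2}\;\EE e^{\langle\lambda,Y\rangle-\frac12\sum\lambda_m^2[Y_m]}
=e^{\frac v2\sum p_m\lambda_m^2}.
\]
So $G$ has the law of $\sqrt v\,Z$. Since $\EE[G\mid W]=Y$, Jensen's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:ito}
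Suppose $a$ takes values in $\{0,1\}$, and let $a'\le a$ be another such process. Given a deterministic $\tau^0$, set
\[
\tau_m=\tau^0_m-\int_0^{\theta_N}\one\{z(s)=m\}\,a'(s)\,ds .
\]
If $\tau_m\ge\sigma^2$ almost surely for every $m$, with a constant $\sigma>0$, then
\[
0\le\EE P(Y,\tau)-P(0,\tau^0)\le\frac1{2\sigma}\,\EE\int_0^{\theta_N}(a-a')\,ds .
\]
\end{lemma}

\begin{proof}
Apply It\^o's formula to $P$ along the running versions of $Y$ and $\tau$. The martingale term has mean zero, since $\nabla_yP$ is bounded and $\EE\theta_N=N$. By \eqref{eq:heat}, the drift is $\frac12(a-a')P_{y_zy_z}$ with $z=z(s)$, and this lies between $0$ and $(a-a')/2\sigma$.
\end{proof}

\subsection{The clocks are nearly deterministic}

For the rest of Section \ref{sec:bounds}, $m_k$ is the coin walk driven by $W$, and $m(s)=m_k$ for $\theta_k<s\le\theta_{k+1}$. The \emph{clock} of state $m$ and the largest final deviation of the clocks are
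\[
L_m(s)=\frac1{p_m}\int_0^s\one\{m(s')=m\}\,ds',\qquad D=\max_m|L_m(\theta_N)-N| .
\]

\begin{lemma}\label{lem:clocks}
For every $r>0$,
\[
\PP(D>r)\le C\exp\Bigl(-\frac{c\,r^2}{T(N+r)}\Bigr).
\]
\end{lemma}

\begin{proof}
Since $H\le2\pi T$, we may assume $r\ge8H$. For $\theta_k\le s<\theta_{k+1}$, write $k(s)=k$ and $\xi_s=W_s-W_{\theta_k}$. Define
\[
S_m(s)=\int_0^s\one\{m(s')=m\}\,dW_{s'},\qquad
R_m(s)=\int_0^s\one\{m(s')=m\}\,\xi_{s'}\,dW_{s'} .
\]
It\^o's formula for $\xi^2$ shows that $p_mL_m(s)+2R_m(s)$ is the number of completed steps from $m$, plus a remainder in $[0,1]$. Apply \eqref{eq:counts} to the $k(s)$ completed steps. Since $|\beta_m|\le H/2$ and $1/p_m\le2H$, we get
\begin{equation}\label{eq:self}
\max_m|L_m(s)-k(s)|\le4H+\|S(s)\|+\|R(s)\| .
\end{equation}

Let $\rho$ be the first time that some clock reaches $N+r$, or $\theta_N$ if that is earlier. If $D>r$, then the left side of \eqref{eq:self} is at least $r$ at $s=\rho$. Hence $\|S(\rho)\|$ or $\|R(\rho)\|$ is at least $r/4$. Both vectors satisfy the hypothesis of Lemma \ref{lem:domination} with $v=N+r$. We apply that lemma to $\varphi(y)=\exp(c\|y\|^2/(vT))$. By Lemma \ref{lem:T} and \eqref{eq:fernique}, $\EE\varphi(\sqrt vZ)\le2$ if $c$ is small enough. Markov's inequality now gives the result.
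\end{proof}

Assume $N\ge T$, and set
\[
\ell=\log(eN/T),\qquad\Delta=C_0\sqrt{NT\ell}.
\]
Since $T\ell\le N$, we have $\Delta\le C_0N$. For $r=j\Delta$ with $j\ge1$, the ratio $r^2/(T(N+r))$ is therefore at least $j\ell\,C_0^2/(1+C_0)$. We fix the absolute constant $C_0$ so large that $\PP(D>j\Delta)\le Ce^{-j\ell}$. Then
\begin{equation}\label{eq:layers}
\sqrt\Delta\,\sum_{j\ge1}\PP(D>j\Delta)^{1/2}\le C\sqrt N\,e^{-\ell/2}\le C\sqrt T .
\end{equation}

\subsection{The upper bound}

\begin{theorem}\label{thm:upper}
Let $N\ge T$. For every family $F$, every initial state, and every $x$,
\[
V_N\le u(N)+Cw\sqrt{T\log(eN/T)} .
\]
If $T'$ is finite, then also
\[
U_N\le u(N)+Cw\sqrt{T\log(eN/T)}+\frac{w\,T'}{\sqrt N}.
\]
\end{theorem}

\begin{proof}
The plan is to give each state a time budget slightly larger than it is likely to need. Overruns are rare, and we estimate them using Lemma \ref{lem:domination}. A further reserve $\sigma^2$ is never spent. It makes $P$ so flat that a forced move earns less than it costs.

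We begin with $U_N$. Fix a policy and a number $\sigma>\Lambda/(1-\mu)$. We realize the policy using the coins supplied by $W$, discarding the coin at each forced step. Let $z_k$ be the resulting state, and let $z(s)=z_k$ for $\theta_k<s\le\theta_{k+1}$. In this proof $S$ denotes the vector defined by the policy's states and moves. The coin walk $m_k$ starts at the same state and uses all the coins. We call an unforced step \emph{displaced} if $z_k\ne m_k$.

\medskip\noindent\textbf{Step 1}: \emph{The expected number of displaced steps is at most $\Lambda\,\EE J$.}
Let $z^{(i)}$ be the walk that obeys the first $i$ forced moves and otherwise follows the coins. Then $z^{(0)}$ is the coin walk and $z^{(J)}$ is the policy's walk. If the $i$th forced move is made from state $z$, then $z^{(i-1)}$ and $z^{(i)}$ agree until that step. Both then move into $\{z_+,z_-\}$, and afterwards they follow the same fresh coins. So the conditional expected number of times at which they differ is at most $\Lambda$. Summing over $i$ proves the claim. Whether a step is displaced is known when it begins, so the expected total duration of the displaced steps is also at most $\Lambda\,\EE J$.

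\medskip\noindent\textbf{Step 2}: \emph{Decomposition of $S$.}
Consider an instant $s$ in a step that is neither forced nor displaced. We give it level $0$ if $L_{m(s)}(s)\le N+\Delta$, and level $j\ge1$ if $N+j\Delta<L_{m(s)}(s)\le N+(j+1)\Delta$. For $j\ge1$, let $Y^j$ be the vector $Y$ obtained when $a$ is the indicator of level $j$. Let $Y^0$ be the one obtained when $a$ is the indicator of level $0$ together with the displaced steps. Then $\sum_{j\ge0}Y^j$ is the contribution of the unforced steps to $S$. With $Y'=\sum_{j\ge1}Y^j$, we therefore have
\begin{equation}\label{eq:split}
\Phi(S)\le\Phi(Y^0)+\Psi(Y')+\mu J .
\end{equation}

\medskip\noindent\textbf{Step 3}: \emph{The main term.}
Apply Lemma \ref{lem:ito} to $Y^0$, with $a'$ the indicator of level $0$ and $\tau_m^0=p_m(N+\Delta)+\sigma^2$. Using Step 1, the monotonicity of $P$ in $\tau$, and \eqref{eq:time}, we get
\begin{align*}
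\EE\Phi(Y^0)&\le u\Bigl(N+\Delta+\frac{\sigma^2}{\min p_m}\Bigr)+\frac{\Lambda}{2\sigma}\,\EE J\\
&\le u(N)+\frac w{\sqrt N}\Bigl(\Delta+\frac{\sigma^2}{\min p_m}\Bigr)+(1-\mu)\,\EE J .
\end{align*}

\medskip\noindent\textbf{Step 4}: \emph{The overruns.}
Consider the seminorm $|y|_F=\Psi(y)+\Psi(-y)$, for which $\EE|Z|_F=2w$. Since $Y'$ has mean zero, $\EE\Psi(-Y')\ge0$, and so $\EE\Psi(Y')\le\EE|Y'|_F$. For $j\ge1$ we have $[Y^j_m]\le\Delta p_m$. Lemma \ref{lem:domination} and \eqref{eq:fernique} thus give $\EE|Y^j|_F^2\le C\Delta w^2$. Moreover $Y^j=0$ unless $D>j\Delta$. By the Cauchy--Schwarz inequality and \eqref{eq:layers},
\[
\EE\Psi(Y')\le Cw\sqrt\Delta\sum_{j\ge1}\PP(D>j\Delta)^{1/2}\le Cw\sqrt T .
\]

\medskip
Substituting Steps 3 and 4 into \eqref{eq:split} gives
\[
\EE[\Phi(S)-J]\le u(N)+Cw\sqrt{T\ell}+\frac{w\sigma^2}{\sqrt N\min p_m}.
\]
We let $\sigma$ decrease to $\Lambda/(1-\mu)$ and apply Lemma \ref{lem:dpp}. This proves the bound on $U_N$.

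For $V_N$ there are no forced or displaced steps. The same argument then works with any $\sigma>0$, whatever the value of $\Lambda$, and we let $\sigma\to0$.
\end{proof}

\subsection{The lower bound}

For the lower bound the market simply tosses coins, and we use a budget that is slightly too small.

\begin{theorem}\label{thm:lower}
Let $N\ge T$. For every family $F$, every initial state, and every $x$,
\[
U_N\ge V_N\ge u(N)-Cw\sqrt{T\log(eN/T)} .
\]
\end{theorem}

\begin{proof}
Let $N'=(N-\Delta)_+$. Apply Lemma \ref{lem:ito} with $z(s)=m(s)$, $a=1$, $a'=\one\{L_{m(s)}(s)\le N'\}$, and $\tau^0_m=p_mN'+\sigma^2$. Letting $\sigma\to0$ gives
\[
u(N')\le\EE P(S,\tau),\qquad\text{where }\tau_m=p_m\bigl(N'-L_m(\theta_N)\bigr)_+\le p_m(D-\Delta)_+ .
\]
By monotonicity in $\tau$ and \eqref{eq:subadd}, $P(S,\tau)\le\Phi(S)+w\sqrt{(D-\Delta)_+}$. Also,
\[
\sqrt{(D-\Delta)_+}\le\sqrt\Delta\sum_{j\ge1}\one\{D>j\Delta\},
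\]
and the right side has mean at most $C\sqrt T$ by \eqref{eq:layers}. Finally, \eqref{eq:time} gives $u(N)-u(N')\le w\Delta/\sqrt N=C_0w\sqrt{T\ell}$. Since $V_N=\EE\Phi(S)$, the theorem follows.
\end{proof}

\subsection{The classic case, when $x=0$}

When $x=0$ we have $u(N)=w\sqrt N$, so our bounds control the \emph{relative} error. The proofs use $T$ only through Lemma \ref{lem:clocks}, so $T$ may be replaced by any comparable number. In view of \eqref{eq:debruijn}, this establishes \eqref{eq:intro}.

For two experts $q$ and $r$, the width is $\|q-r\|_{L^2(p)}/\sqrt{2\pi}$, which is the prefactor found in \cite{DK}. For the family of all functions $\{\pm1\}^d\to[-\mu,\mu]$, it is $\mu\sqrt{2^{d+1}/\pi}$.

More generally, the regret inherits the known properties of Gaussian processes. Recall Talagrand's functional of a metric space $(E,\rho)$:
\[
\gamma_\alpha(E,\rho)=\inf\sup_{e\in E}\sum_{n\ge0}2^{n/\alpha}\operatorname{diam}A_n(e).
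\]
The infimum is over increasing sequences of partitions, with one cell when $n=0$ and at most $2^{2^n}$ cells when $n\ge1$, and $A_n(e)$ is the cell containing $e$.

\begin{corollary}\label{cor:geometry}
Let $x=0$ and $N\ge CT$. Then every family $F$ satisfies
\[
c\sqrt N\,\gamma_2(F,L^2(p))\le V_N\le C\sqrt N\,\gamma_2(F,L^2(p)).
\]
Replacing $F$ by its image under a contraction of $L^2(p)$ multiplies $V_N$ by at most $1+C\sqrt{(T/N)\log(eN/T)}$. The two-sided bound also holds for $U_N$ when $N\ge C(T+T')$.
\end{corollary}

\begin{proof}
The width is comparable to $\gamma_2(F,L^2(p))$ by the majorizing measure theorem \cite{Tal}. It does not increase under contractions, by the Sudakov--Fernique inequality. Now apply Theorems \ref{thm:upper} and \ref{thm:lower}.
\end{proof}

\section{The thresholds are sharp}\label{sec:sharp}

We take $x=0$ throughout this section. We have shown that $V_N/(w\sqrt N)\to1$ when $N/T\to\infty$, and that $U_N/(w\sqrt N)\to1$ when $N/(T+T')\to\infty$. We now construct families for which these conclusions fail at shorter horizons.

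\subsection{Unrestricted bids, on any graph}

\begin{theorem}\label{thm:statistical}
On every graph and for every $N\ge1$,
\[
\inf_{F,\,m_0}\ \frac{V_N}{w(F)\sqrt N}\le C\min\Bigl\{\frac{N+H}{\sqrt{NT}},\ \Bigl(\frac NT\Bigr)^{1/10}\Bigr\},
\]
where the infimum is over initial states and finite families with at least two members.
\end{theorem}

\begin{proof}
Call the infimum $\vartheta$; we may assume it is positive. The ratio is unchanged when $F$ is multiplied by a positive constant, so we may ignore the condition $|q|\le\mu$.

We first use one expert for each edge. Let $F$ consist of the functions $\beta_m\pm\one_m/p_m$. Since $|S_m|\le n_m$, \eqref{eq:counts} gives
\[
\langle\beta_m,S\rangle\pm\frac{S_m}{p_m}\le N+H .
\]
Hence $V_N\le N+H$. On the other hand, $w(F)=\EE\max_m(\zeta_m+|g_m|/\sqrt{p_m})$. This is at least $\EE\max\zeta_m$. Averaging over the symmetry $g\to-g$ shows that it is also at least $\EE\max|g_m|/\sqrt{p_m}$. Therefore $2w(F)\ge\sqrt{2T}$, and
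\begin{equation}\label{eq:edge}
\vartheta\le\sqrt2\,\frac{N+H}{\sqrt{NT}} .
\end{equation}

To eliminate $H$, we use the families $\{\one_m,-\one_m\}$. For the coin walk started at $z$, put $G(z,m)=\EE_zn_m/N$ and $Q(z,m)=\PP_z(n_m>0)$. Let $\epsilon=2\vartheta^2/\pi$. Since $\EE S_m^2=\EE n_m$, the definition of $\vartheta$ and the Cauchy--Schwarz inequality give
\[
\epsilon\,p_m\le\frac{(\EE_z|S_m|)^2}N\le Q(z,m)\,G(z,m).
\]
In particular $G(z,m)\ge\epsilon p_m$, and so $\epsilon\le1$. Now take square roots, average over $z$ using $p$, and apply Cauchy--Schwarz again. Since $\sum_zp_zG(z,m)=p_m$, the result is $\sum_zp_zQ(z,m)\ge\epsilon$.

Starting from any $z$, wait for a uniformly random number of steps in $\{0,\dots,N-1\}$, and then for $N$ more. The probability of reaching $m$ is at least $\sum_{z'}G(z,z')Q(z',m)\ge\epsilon^2$. Therefore $H\le2N/\epsilon^2$. With \eqref{eq:edge}, this gives $\vartheta^5\le C\sqrt{N/T}$.
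\end{proof}

\subsection{Restricted bids, on the de Bruijn graph}

When the investor's bids are restricted, the market has a new option. It can wait until a moderately rare pattern has almost appeared, and then pay for a few moves to complete it. The pattern stays in the experts' memory for almost $d$ steps.

\begin{theorem}\label{thm:strategic}
Fix $\mu$, and consider de Bruijn graphs with $d\to\infty$. Suppose $N=N(d)$ satisfies $N\ge2^d$ and $N/(d^22^d)\to0$. Then, for any choice of initial states,
\[
\sup_F\ \frac{U_N}{w(F)\sqrt N}\to\infty .
\]
\end{theorem}

\begin{proof}
Write $\lambda=N2^{-d}\ge1$ and $l=\lceil\log_2d\rceil$. Fix an integer $j\ge1$, and take $d$ so large that $l+j\le d/2$ and $N\ge12d$. Let $A$ be the set of states containing $l+j$ consecutive up moves. Then $|A|\le d2^{d-l-j}\le2^{d-j}$. Let $F$ consist of the functions that equal $\pm\mu$ at each state of $A$ and vanish elsewhere. Then $\Phi(y)=\mu\sum_{m\in A}|y_m|$, and
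\begin{equation}\label{eq:gaussvalue}
w(F)\sqrt N\le\mu|A|\sqrt\lambda\le\mu\,2^{-j}N/\sqrt\lambda .
\end{equation}

The market plays in rounds. In each round it
\begin{enumerate}
\item[(i)] tosses coins until it has produced $l$ consecutive up moves;
\item[(ii)] forces $j$ more up moves; and
\item[(iii)] tosses $d$ coins.
\end{enumerate}
Clearly $J\le2jN/d$. Stage (i) has mean length $2^{l+1}-2\le4d$, so the rounds have i.i.d.\ lengths with mean at most $6d$. By Wald's identity, the expected number of completed rounds is at least $N/(6d)-1\ge N/(12d)$. In each of them, at least $d/2$ steps of stage (iii) are taken from states in $A$. Let $n_m'$ be the number of unforced steps from $m$, and let $S'_m$ be the sum of the corresponding moves. We have shown that
\begin{equation}\label{eq:timeinA}
\sum_{m\in A}\EE n_m'\ge N/24 .
\end{equation}

Next we check that these visits are spread out. Any $d$ consecutive steps include at most $j$ forced ones. So, given the past, the probability of being at $m$ after $i$ more steps is at most $2^{j-\min\{i,d\}}$. The conditional expected number of later visits to $m$ is therefore at most $2^j(1+\lambda)$, and it follows that
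\[
\EE (n_m')^2\le5\cdot2^j\lambda\,\EE n_m' .
\]
Now $\EE(S_m')^2=\EE n_m'$, and $\EE(S_m')^4\le C\,\EE(n_m')^2$ by Burkholder's inequality. H\"older's inequality then gives $\EE|S_m'|\ge c\,\EE n_m'/\sqrt{2^j\lambda}$.

By Lemma \ref{lem:dpp} and \eqref{eq:timeinA},
\[
U_N\ge\mu\sum_{m\in A}\EE|S_m'|-2\,\EE J\ge\frac{c\mu N}{\sqrt{2^j\lambda}}-\frac{4jN}d .
\]
The last term is negligible, since $\sqrt\lambda/d\to0$. Comparing with \eqref{eq:gaussvalue}, we see that the lower limit of the ratio is at least $c2^{j/2}$. Since $j$ was arbitrary, the theorem follows.
\end{proof}

\section{Appendix: blanket times without reversibility}\label{sec:appendix}

Let $X_t$ be an irreducible continuous-time Markov chain on a finite set $M$ of at least two states, with generator $Q$ and stationary distribution $p$. In this section $x$ and $y$ denote states. We define $h_y$, $\kappa$, and $H$ from the expected hitting times, as in Section \ref{sec:graph}. The local times are $L_y(t)=p_y^{-1}\int_0^t\one\{X_s=y\}\,ds$. For $0<\delta<1$, the \emph{blanket time} is
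\[
B_\delta=\max_x\EE_x\tau_\delta,\qquad\text{where }\tau_\delta=\inf\{t>0:\ L_y(t)\ge\delta t\text{ for all }y\}.
\]
This is the continuous-time form of a notion due to Winkler and Zuckerman \cite{WZ}. Put $\gamma=\gamma_2(M,\sqrt\kappa)$, and note that $H\le\gamma^2$.

\begin{theorem}\label{thm:blanket}
There are positive constants $c_\delta$ and $C_\delta$, depending only on $\delta$, such that every such chain satisfies
\[
c_\delta\,\gamma^2\le B_\delta\le C_\delta\,\gamma^2 .
\]
\end{theorem}

For the coin walk run at rate one, $\gamma^2$ is comparable to $T$, by Lemma \ref{lem:T} and the majorizing measure theorem. For reversible chains, Ding, Lee, and Peres \cite{DLP} showed that both the blanket time and the cover time are comparable to $\gamma^2$. The assertion about the cover time does not extend. On a directed cycle of length $n$ the cover time is $n-1$, whereas $\gamma^2\asymp n\log n$.

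The upper bound is a chaining argument of a familiar kind \cite{KKLV,DLP}; the lower bound is the main point. For related work on local times of nonsymmetric processes, see \cite{EK}.

\subsection{Preliminaries and the upper bound}

For an edge $e=(x,x')$, let $\omega_e=p_xQ_{xx'}$ and $\nabla_eh=h(x')-h(x)$. Stationarity gives $\sum_e\omega_e\nabla_eh=0$ for every $h$. Since $Qh_y=-1+\one_y/p_y$, the process
\[
K_y(t)=h_y(X_t)-h_y(X_0)+t-L_y(t)
\]
is a martingale. For $h=h_x-h_y$ we have
\begin{equation}\label{eq:increments}
|\nabla_eh|\le\kappa(x,y),\qquad
\sum_e\omega_e(\nabla_eh)^2=-2\sum_zp_zh(z)\,Qh(z)=2\kappa(x,y).
\end{equation}
The first relation follows from the triangle inequality for hitting times.

Let $t\ge\gamma^2$. Let $\rho$ be the first time that some local time reaches $2t$, or $t$ if that is earlier. Up to time $\rho$, the martingale $K_x-K_y$ has jumps of size at most $\kappa=\kappa(x,y)$ and predictable variation at most $4t\kappa$. Freedman's inequality \cite{Fr} gives
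\[
\PP\bigl(|K_x(\rho)-K_y(\rho)|>C(\sqrt{vt\kappa}+v\kappa)\bigr)\le2e^{-v}\qquad\text{for }v>0 .
\]
By generic chaining with two distances \cite[Theorem 3.5]{Di}, the $L^4$ norm of $\max_{x,y}|K_x(\rho)-K_y(\rho)|$ is at most $C(\sqrt t\,\gamma+\gamma_1(M,\kappa))$. The definitions show that $\gamma_1(M,\kappa)\le\gamma^2$. Since $\sum p_yL_y(\rho)=\rho$, it follows that $\max_y|L_y(\rho)-\rho|$ has $L^4$ norm at most $C\sqrt t\,\gamma$.

If this maximum is less than $(1-\delta)t$, then $\rho=t$ and $\tau_\delta\le t$. Hence $\PP(\tau_\delta>t)\le C(1-\delta)^{-4}\gamma^4/t^2$. Integration in $t$ gives $B_\delta\le C_\delta\gamma^2$.

\subsection{The lower bound at a fixed time}

\begin{lemma}\label{lem:fixed}
Suppose $\PP_x(\min_yL_y(t)\ge\delta t)\ge1/2$ for some $t>0$ and every $x$. Then $\gamma^2\le C\delta^{-6}t$.
\end{lemma}

We shall use Talagrand's growth theorem \cite[Theorem 2.9.1]{Tal}, which says the following. Let $\mathcal F$ be a nonnegative increasing function on the subsets of a finite metric space $(M,\rho)$. Let $r\ge8$ be an integer and let $c_*>0$. Suppose that
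\begin{equation}\label{eq:growth}
\mathcal F\Bigl(\bigcup_{i\le k}A_i\Bigr)\ge c_*\,a\sqrt{\log k}+\min_{i\le k}\mathcal F(A_i)
\end{equation}
whenever $k=2^{2^n}$ with $n\ge1$, the points $y_1,\dots,y_k$ have mutual distances in $[a,2ar]$, and each $A_i$ is a nonempty subset of the ball of radius $2a/r$ about $y_i$. Then
\[
\gamma_2(M,\rho)\le Cr\bigl(\mathcal F(M)/c_*+\operatorname{diam}M\bigr).
\]

\begin{proof}[Proof of Lemma \ref{lem:fixed}]
In each time interval of length $t$, all the local times gain at least $\delta t$ with conditional probability at least $1/2$. In particular $H\le2t$.

\medskip\noindent\textbf{Step 1}: \emph{Comparison with independent edges.}
Let $s\ge4t$, and let $\sigma$ be the first time at which all the local times are at least $s$. Then $\EE\sigma\le2t\lceil s/(\delta t)\rceil\le4s/\delta$.

We use the standard construction of the chain from independent Poisson processes $\Pi_e$ of rates $\omega_e$: the number of traversals of $e=(x,x')$ up to a given time is $\Pi_e(L_x)$. Writing $\tilde\Pi_e(v)=\Pi_e(v)-\omega_ev$, we have
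\[
K_y(\sigma)=\sum_{e=(x,x')}\tilde\Pi_e(L_x(\sigma))\,\nabla_eh_y .
\]
Fix $x$. Consider the filtration that reveals, at time $v$, the processes of the edges leaving $x$ up to time $v$, together with the entire processes of all other edges. In this filtration $L_x(\sigma)$ is an integrable stopping time, and it is at least $s$. By optional stopping, the conditional expectation of $K_y(\sigma)$, given all the processes on $[0,s]$, is $\sum_e\tilde\Pi_e(s)\nabla_eh_y=\sum_e\Pi_e(s)\nabla_eh_y$.

Local times are nonnegative, so $K_y(\sigma)\le H+\sigma$ for every $y$. Jensen's inequality therefore gives
\[
\EE\max_y\sum_e\Pi_e(s)\nabla_eh_y\le6s/\delta .
\]

Let $\omega=\sum\omega_e$ and $n=\lfloor s\omega\rfloor$. By \eqref{eq:increments} we have $\omega\ge1/H$, so $s\omega/2\le n\le s\omega$. Choose $n$ edges $e_1,\dots,e_n$ independently, with probabilities $\omega_e/\omega$. Define the centered variables $\Xi_y$ and the functional $\mathcal F$ by
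\[
\Xi_y=\sum_{j\le n}\nabla_{e_j}h_y,\qquad\mathcal F(A)=\EE\max_{y\in A}\Xi_y .
\]
The expected maximum is nonnegative and increases with the number of edges. A Poisson variable of mean $s\omega$ is at least $n$ with probability at least $1/2$. Hence
\begin{equation}\label{eq:Fbound}
\mathcal F(M)\le12s/\delta .
\end{equation}

\medskip\noindent\textbf{Step 2}: \emph{If $A$ consists of $k\ge2$ states with mutual commute times at least $a^2$, then}
\begin{equation}\label{eq:entropy}
a^2\log k\le Ct/\delta .
\end{equation}
Since $a^2\le4t$, we may assume $k\ge4$. Watching $X$ only while it is in $A$ gives another Markov chain. Let $\omega'_{xy}$ be its rate of jumps from $x$ to $y\ne x$ per unit of $L_x$, and let $\omega'_x=\sum_y\omega'_{xy}$.

We need the nonreversible form of Foster's theorem (cf.\ \cite{Te}), whose proof is short. The operator $\mathcal Lh(x)=\sum_y\omega_{xy}'(h(x)-h(y))$ acts on the $(k-1)$-dimensional space of functions on $A$ with sum zero. Its symmetric part $\Sigma$ is positive definite there. With $v_{xy}=\one_x-\one_y$, we have $\mathcal L(h_y-h_x)=v_{xy}$, and so $\kappa(x,y)=\langle v_{xy},\mathcal L^{-1}v_{xy}\rangle$. Stationarity gives $\sum\omega'_{xy}v_{xy}v_{xy}^T=2\Sigma$. Since $\Sigma^{-1/2}\mathcal L\Sigma^{-1/2}$ is the identity plus an antisymmetric operator,
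\[
\sum_{x,y}\omega'_{xy}\,\kappa(x,y)=2\operatorname{tr}(\Sigma\mathcal L^{-1})\le2(k-1).
\]
Thus $\sum_x\omega_x'\le2k/a^2$. Fixing $o\in A$, we can therefore find a set $A'\subset A\setminus\{o\}$ of at least $k/4$ states with $\omega_y'\le4/a^2$.

Start the chain at $o$, and let $\theta$ be the time at which $L_o$ reaches $12t$. Since $\EE L_o(t)\le t+H\le3t$, we have $\theta>t$ with probability at least $3/4$. The hypothesis of the lemma then gives
\begin{equation}\label{eq:quarter}
\PP\bigl(\min_yL_y(\theta)\ge\delta t\bigr)\ge1/4 .
\end{equation}
Optional stopping for $K_y-K_o$ gives $\EE L_y(\theta)=12t$. So the number $\nu_y$ of sojourns of the watched chain at $y\in A'$ before $\theta$ has mean $12t\omega_y'$. With probability at least $7/8$, at least half of these states have $\nu_y\le192\,t\omega_y'\le768\,t/a^2$.

Condition on the sequence of states of the watched chain and on its sojourns at $o$. This determines the $\nu_y$. The local times of the other sojourns are then independent exponentials, with rate $\omega_y'$ at $y$. Each is less than $\delta/(192\,\omega_y')$ with probability at least $\delta/400$. So each of the states just mentioned independently has $L_y(\theta)<\delta t$ with probability at least $\epsilon=(\delta/400)^{768t/a^2}$. By \eqref{eq:quarter}, $1/8\le(1-\epsilon)^{k/8}$. Thus $k\epsilon\le8\log8$, which implies \eqref{eq:entropy}.

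\medskip
We now choose $r=\lceil C_1\delta^{-1/2}\rceil$ and $s=C_2r^4t/\delta$, where $C_1$ and $C_2$ are large absolute constants. Let $y_i$ and $A_i$ be as in \eqref{eq:growth}, for the metric $\sqrt\kappa$. By \eqref{eq:entropy}, we can choose $C_2$ so that
\begin{equation}\label{eq:small}
16\,r^4a^2\log k\le s .
\end{equation}

\medskip\noindent\textbf{Step 3}: \emph{A Sudakov inequality,} $\mathcal F(\{y_1,\dots,y_k\})\ge ca\sqrt{s\log k}$.
The variables $\Xi_y$ are not symmetric, so we argue directly, using exponential weights. Let $\lambda=\sqrt{\log k}/(a\sqrt s)$, and let $\Xi_i^j$ be the sum of the first $j$ terms of $\Xi_{y_i}$. Let $\alpha^j$ be the probability vector proportional to $(e^{\lambda\Xi^j_i})_{i\le k}$, and put
\[
\psi_j=\EE\log\Bigl(\frac1k\sum_ie^{\lambda\Xi_i^j}\Bigr)\ge0 .
\]
By \eqref{eq:increments} and \eqref{eq:small}, for each $e$ the numbers $\lambda\nabla_eh_{y_i}$ lie in an interval of length one. Any random variable $\xi$ with such a range satisfies $\log\EE e^\xi\ge\EE\xi+c\operatorname{Var}\xi$. We apply this with $i$ distributed according to $\alpha^j$, and then average over the next edge. Using \eqref{eq:increments}, we obtain
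\[
\psi_{j+1}-\psi_j\ge\frac{c\lambda^2}\omega\,\EE\sum_{i,i'}\alpha_i^j\alpha_{i'}^j\,\kappa(y_i,y_{i'})
\ge\frac{c\lambda^2a^2}\omega\bigl(1-\EE\max_i\alpha_i^j\bigr).
\]
If $\EE\max_i\alpha_i^j\le1/2$ for all $j<n$, then $\lambda\,\EE\max_i\Xi_{y_i}\ge\psi_n\ge c\log k$. Otherwise, choose $j$ for which this fails. Since $k\ge4$, the concavity of the logarithm on $[1,k]$ gives
\[
\lambda\,\EE\max_i\Xi_{y_i}\ge\lambda\,\EE\max_i\Xi_i^j=\psi_j+\EE\log\bigl(k\max_i\alpha_i^j\bigr)\ge\tfrac13\log k .
\]
The claim follows in either case.

\medskip\noindent\textbf{Step 4}: \emph{The growth condition.}
Let $\Gamma_i=\max_{y\in A_i}(\Xi_y-\Xi_{y_i})$, so that $\EE\Gamma_i=\mathcal F(A_i)$. Each sum inside this maximum has independent centered terms bounded by $b=4a^2/r^2$, and has variance at most $2sb$. The lower-tail inequality of Klein and Rio \cite{KR} gives
\[
\PP(\Gamma_i\le\EE\Gamma_i-v)\le\exp\Bigl(-\frac{cv^2}{sb+b\,\EE\Gamma_i+bv}\Bigr).
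\]
A union bound, together with \eqref{eq:Fbound} and \eqref{eq:small}, yields
\[
\EE\max_i(\EE\Gamma_i-\Gamma_i)\le C\Bigl(\sqrt{\delta^{-1}sb\log k}+b\log k\Bigr)\le\frac{Ca\sqrt{s\log k}}{r\sqrt\delta}.
\]
If $C_1$ is large enough, this is at most half the lower bound in Step 3. Moreover
\[
\mathcal F\Bigl(\bigcup_iA_i\Bigr)=\EE\max_i(\Xi_{y_i}+\Gamma_i)
\ge\EE\max_i\Xi_{y_i}+\min_i\mathcal F(A_i)-\EE\max_i(\EE\Gamma_i-\Gamma_i).
\]
So \eqref{eq:growth} holds with $c_*=c\sqrt s$. The growth theorem and \eqref{eq:Fbound} now give
\[
\gamma\le Cr\bigl(\sqrt s/\delta+\sqrt t\,\bigr)\le C\delta^{-3}\sqrt t .\qedhere
\]
\end{proof}

\subsection{The lower bound for the blanket time}

There is a state $x$ with $\PP_x(\tau_\delta\le H/4)<1/2$. Otherwise every expected hitting time would be at most $H/2$. Let $t\ge H/4$, and suppose that $\epsilon=\PP_x(t<\tau_\delta\le2t)$ is positive.

From any state, the chain reaches $x$ within time $8t$ with probability at least $1/2$. So in time $10t$ all the local times gain at least $\delta t$ with probability at least $\epsilon/2$. By repeating this trial $\lceil2/\epsilon\rceil$ times, we see that the hypothesis of Lemma \ref{lem:fixed} holds at time $30t/\epsilon$, with $\delta\epsilon/30$ in place of $\delta$. Therefore $\gamma^2\le C\delta^{-6}\epsilon^{-7}t$, that is,
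\[
\PP_x(t<\tau_\delta\le2t)\le C\bigl(t/(\delta^6\gamma^2)\bigr)^{1/7}.
\]
We sum this over those times $t=2^iH/4$, $i\ge0$, that do not exceed $c\delta^6\gamma^2$. If $c$ is small, the sum is at most $1/4$. Hence $\PP_x(\tau_\delta>c\delta^6\gamma^2)\ge1/4$. This gives the lower bound and completes the proof of Theorem \ref{thm:blanket}. \qed

\begin{thebibliography}{99}
\bibitem{BEK} E. Bayraktar, I. Ekren, and N. Kolliopoulos. Prediction with five experts and geometric stopping: a probabilistic construction and analytic verification. arXiv:2609.17986, 2026.
\bibitem{BDR} A. Block, Y. Dagan, and A. Rakhlin. Majorizing measures, sequential complexities, and online learning. \emph{Proc. COLT}, 2021. arXiv:2102.01729.
\bibitem{CD} J. Calder and N. Drenska. Asymptotically optimal strategies for online prediction with history-dependent experts. \emph{J. Fourier Anal. Appl.} 27, 2021. arXiv:2008.13703.
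\bibitem{CD5} J. Calder and N. Drenska. The finite-horizon five-expert prediction problem. arXiv:2609.38035, 2026.
\bibitem{CD6} J. Calder and N. Drenska. On prediction from expert advice with more than five experts. arXiv:2610.05186, 2026.
\bibitem{CFH} N. Cesa-Bianchi, Y. Freund, D. Haussler, D. Helmbold, R. Schapire, and M. Warmuth. How to use expert advice. \emph{J. ACM} 44, 1997.
\bibitem{CBL99} N. Cesa-Bianchi and G. Lugosi. On prediction of individual sequences. \emph{Ann. Statist.} 27, 1999.
\bibitem{CBL} N. Cesa-Bianchi and G. Lugosi. \emph{Prediction, Learning, and Games}. Cambridge University Press, 2006.
\bibitem{Cover} T. Cover. Behavior of sequential predictors of binary sequences. \emph{Trans. Fourth Prague Conference on Information Theory}, 1965.
\bibitem{DLP} J. Ding, J. R. Lee, and Y. Peres. Cover times, blanket times, and majorizing measures. \emph{Ann. of Math.} 175, 2012.
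\bibitem{Di} S. Dirksen. Tail bounds via generic chaining. \emph{Electron. J. Probab.} 20, 2015.
\bibitem{DS} P. Doyle and J. Steiner. Commuting time geometry of ergodic Markov chains. Preprint, 2011.
\bibitem{DC} N. Drenska and J. Calder. Online prediction with history-dependent experts: the general case. \emph{Comm. Pure Appl. Math.} 76, 2023.
\bibitem{DK2} N. Drenska and R. V. Kohn. Prediction with expert advice: a PDE perspective. \emph{J. Nonlinear Sci.} 30, 2020.
\bibitem{DK} N. Drenska and R. V. Kohn. A PDE approach to the prediction of a binary sequence with advice from two history-dependent experts. \emph{Comm. Pure Appl. Math.} 76, 2023. arXiv:2007.12732.
\bibitem{EK} N. Eisenbaum and H. Kaspi. On the continuity of local times of Borel right Markov processes. \emph{Ann. Probab.} 35, 2007.
\bibitem{FMG} M. Feder, N. Merhav, and M. Gutman. Universal prediction of individual sequences. \emph{IEEE Trans. Inform. Theory} 38, 1992.
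\bibitem{Fr} D. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3, 1975.
\bibitem{KKLV} J. Kahn, J. H. Kim, L. Lov\'asz, and V. Vu. The cover time, the blanket time, and the Matthews bound. \emph{Proc. FOCS}, 2000.
\bibitem{KR} T. Klein and E. Rio. Concentration around the mean for maxima of empirical processes. \emph{Ann. Probab.} 33, 2005.
\bibitem{LT} M. Ledoux and M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{RST} A. Rakhlin, K. Sridharan, and A. Tewari. Online learning via sequential complexities. \emph{J. Mach. Learn. Res.} 16, 2015.
\bibitem{Tal} M. Talagrand. \emph{Upper and Lower Bounds for Stochastic Processes}, second edition. Springer, 2021.
\bibitem{Te} P. Tetali. An extension of Foster's network theorem. \emph{Combin. Probab. Comput.} 3, 1994.
\bibitem{WZ} P. Winkler and D. Zuckerman. Multiple cover time. \emph{Random Structures Algorithms} 9, 1996.
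\end{thebibliography}

\end{document}
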